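\documentclass[10pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,mathtools,url}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Mix}{Mix}
\DeclareMathOperator{\rad}{rad}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title[A curvature characterization of K\"ahler C-spaces]{Mixed scalar curvature
and a characterization of K\"ahler C-spaces of higher rank}
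\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C55; Secondary 53C24, 32M10, 14J45, 14M15}
\keywords{K\"ahler C-space, generalized flag manifold, mixed scalar curvature,
Fano manifold, totally geodesic fibration.}

\begin{abstract}
We give a curvature characterization of the irreducible K\"ahler C-spaces with
$b_2\geq3$. The mixed scalar curvature of a complex tangent subspace is the sum
of the bisectional curvatures between the subspace and its orthogonal
complement. First we show that it is nonnegative for every invariant K\"ahler
metric on a generalized flag manifold. We then prove the converse: an
irreducible compact K\"ahler manifold with positive Ricci curvature, nonnegative
mixed scalar curvature, and $b_2\geq3$ is a generalized flag manifold, and its
metric is homogeneous. The converse is false for $b_2=1$. For $b_2=2$ we obtain
two totally geodesic fibrations with homogeneous fibers. The proofs use a
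sum-of-squares identity, adjunction to log canonical centers, convexity of the
moment map, and the recognition of complete flag manifolds by their
$\PP^1$-fibrations.
\end{abstract}
\maketitle

\section{Introduction}

The theorems of Mori \cite{Mor79}, Siu and Yau \cite{SY80}, and Mok \cite{Mok88}
show that a simply connected compact K\"ahler manifold with nonnegative
bisectional curvature is biholomorphic to a Hermitian symmetric space. These
spaces form a small part of the class of K\"ahler C-spaces, or generalized flag
manifolds. One would like a weaker inequality for the K\"ahler curvature tensor
that holds on every C-space and still forces homogeneity. This problem is a
metric counterpart of the conjecture of Campana and Peternell \cite{CP91}.

Several inequalities have been tested. Nonnegative quadratic bisectional
curvature, studied by Wu, Yau, and Zheng \cite{WYZ09}, is too strong. It makes
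harmonic $(1,1)$-forms parallel, so it excludes all irreducible C-spaces with
$b_2\geq2$, and Chau and Tam \cite{CT13} found that it also fails on some with
$b_2=1$. Positive orthogonal Ricci curvature \cite{NZ18} allows nonhomogeneous
projective bundles, as shown by Ni, Wang, and Zheng \cite{NWZ21}. Ni \cite{Ni21}
and Ni and Zheng \cite{NZ25} then proposed the cross quadratic bisectional
curvature and its dual. Li and Petersen \cite{LP26} recently verified the
proposed inequalities for the K\"ahler-Einstein metric of every C-space; see
also \cite{JZ26} for the classical types. In the same paper they constructed a
nonhomogeneous K\"ahler-Einstein manifold with $b_2=3$ that satisfies them
strictly.

We solve the problem for irreducible manifolds with $b_2\geq3$. The inequality
is linear in the curvature tensor, and the metric need not be Einstein.

\subsection{Mixed scalar curvature}

Let $(M,g)$ be a K\"ahler manifold of dimension $n$ and let
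$S\subset T^{1,0}_xM$ be a complex subspace. Choose a unitary frame in which
$e_1,\ldots,e_k$ span $S$, and set
\[
\Mix(S)=\sum_{i\leq k<j}R(e_i,\bar e_i,e_j,\bar e_j).
\]
Up to a constant factor, this is the \emph{mixed scalar curvature} of the
splitting $S\oplus S^\perp$ used in foliation theory \cite{Wal90}. We write
$\Mix\geq0$ if it is nonnegative for all $x$ and $S$. For $k=1$ it is the
orthogonal Ricci curvature. Quadratic bisectional curvature is the expression
$\sum R_{i\bar ij\bar j}(a_i-a_j)^2$, and $\Mix\geq0$ asks for its
nonnegativity only when all $a_i\in\{0,1\}$.

\begin{theorem}\label{thm:flag}
Every invariant K\"ahler metric on a generalized flag manifold has $\Mix\geq0$.
\end{theorem}

For lines and the K\"ahler-Einstein metric, this follows from the upper bound
for the Calabi operator in \cite[Theorem~1.2]{LP26}; earlier cases are in
\cite{NWZ21}. Our proof writes $\Mix(S)$ as a sum of squares and does not
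distinguish Lie types. It starts from Lohove's curvature formula \cite{Loh19}.
The use of an integral along the grading was suggested by the formula for
holomorphic sectional curvature in \cite[Section~3]{LP26}.

\subsection{Rigidity in higher rank}

Our main result is the converse. Irreducibility is meant in the sense of
de~Rham.

\begin{theorem}\label{thm:main}
Let $(M,g)$ be an irreducible compact K\"ahler manifold with $b_2(M)\geq3$. The
following are equivalent.
\begin{enumerate}
\item $\Ric>0$ and $\Mix\geq0$.
\item $M$ is Fano and $\Mix\geq0$.
\item $M$ is a K\"ahler C-space and $g$ is homogeneous.
\end{enumerate}
\end{theorem}

In particular, a Fano manifold with $b_2\geq3$ that is not a product is rational
homogeneous if and only if it carries a K\"ahler metric with $\Mix\geq0$. The
condition passes to the factors of a Riemannian product. Hence every Fano
manifold with $\Mix\geq0$ is the isometric product of a homogeneous C-space and
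of irreducible factors with $b_2\leq2$.

The threshold three has the same origin as in Tits' classification of spherical
buildings \cite{Tit74} and in the homogeneity theorem for isoparametric
submanifolds of Thorbergsson \cite{Tho91} and Olmos \cite{Olm93}. In rank at
least three, any two elementary fibrations fit inside a proper fibration, and we
prove that the fibers of a proper fibration are homogeneous. This allows us to
assemble a bundle of complete flags over $M$. We identify its total space by the
theorem of Occhetta, Sol\'a Conde, Watanabe, and Wi\'sniewski
\cite{OSWW17,OSW16}. The strategy of passing to complete flags comes from their
work on the Campana--Peternell conjecture. We neither assume nor use nefness of
the tangent bundle.

\subsection{Contractions and small second Betti number}

The main step is a structure theorem with no restriction on $b_2$. A
\emph{contraction} is a surjective morphism with connected fibers onto a normal
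projective variety. We call it \emph{nontrivial} if it is neither constant nor
an isomorphism.

\begin{theorem}\label{thm:structure}
Let $M$ be a Fano manifold with a K\"ahler metric $g$ satisfying $\Mix\geq0$,
and let $\pi:M\to N$ be a nontrivial contraction.
\begin{enumerate}
\item The map $\pi$ is a submersion with totally geodesic fibers, and $\Mix$
vanishes on their tangent spaces.
\item If $g$ is irreducible, then the holonomy group of $\pi$ is compact and
semisimple and acts transitively on the fiber. Thus each fiber is a C-space with
a homogeneous metric.
\end{enumerate}
\end{theorem}

Part (1) parallels the smoothness of contractions for nef tangent bundles
\cite{DPS94}. The Gauss equation was combined with Mori theory in \cite{NWZ21}
to study positive orthogonal Ricci curvature in dimensions three and four.
Testing subspaces of every dimension lets us apply it to whole fibers.

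Some hypothesis on $b_2$ is necessary in Theorem~\ref{thm:main}: Fermat cubics
of large dimension have $\Ric>0$, $\Mix\geq0$, and finite automorphism group. We
do not know whether the theorem holds for $b_2=2$. In that case
Theorem~\ref{thm:structure} gives two totally geodesic fibrations with
homogeneous fibers.

Section~\ref{sec:prelim} collects the results that we quote.
Section~\ref{sec:flag} proves Theorem~\ref{thm:flag}. The two parts of
Theorem~\ref{thm:structure} are proved in Sections~\ref{sec:contr} and
\ref{sec:hol}, and Theorem~\ref{thm:main} in Section~\ref{sec:main}.
Section~\ref{sec:ex} contains the examples.

\section{Preliminaries}\label{sec:prelim}

We normalize the curvature so that the Fubini--Study metric has
$R_{a\bar bc\bar d}=\delta_{ab}\delta_{cd}+\delta_{ad}\delta_{cb}$. The K\"ahler
form is denoted by $\omega$.

\subsection{Invariant metrics on flag manifolds}

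Consider a flag manifold of a compact semisimple group with complexified Lie
algebra $\fg$. Let $B$ be an invariant form that is negative definite on the
compact real form, let $U^*$ be minus the conjugate of $U$, and put
$\langle U,V\rangle=B(U,V^*)$. This is a Hermitian inner product, with norm
$\|\cdot\|$, and $[U,V]^*=[V^*,U^*]$. An invariant K\"ahler metric is described
by a self-adjoint inner derivation $D$ of $\fg$. The sum $\fm_+$ of its positive
eigenspaces is the holomorphic tangent space at the origin, and
\[
g(X,\overline Y)=\langle DX,Y\rangle,\qquad X,Y\in\fm_+ .
\]
Every such metric has positive Ricci curvature \cite[Chapter~8]{Bes87}. We use
Lohove's curvature formula \cite[Proposition~16]{Loh19} in the form given in
\cite[Proposition~2.1]{LP26}. If $X,U,Y,V\in\fm_+$ have eigenvalues $a,b,c,d$,
then $R(X,\overline U,Y,\overline V)$ vanishes unless $a+c=b+d$, in which case
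\begin{equation}\label{eq:lohove}
\begin{aligned}
(a+c)\,R(X,\overline U,Y,\overline V)={}&\min(a,b)\min(c,d)\,B([X,U^*],[Y,V^*])\\
&+\min(a,d)\min(c,b)\,B([X,V^*],[Y,U^*]).
\end{aligned}
\end{equation}

A flag manifold is encoded by a Dynkin diagram with $b_2$ painted nodes. The
white nodes form the diagram of the semisimple part of the isotropy group. Its
contractions are obtained by turning some of the painted nodes white.

\subsection{Fano manifolds}

We use the following standard facts \cite{KM98,Kol96}. A Fano manifold $M$ is
simply connected and has $\chi(\mathcal O_M)=1$. In particular, it is not a
nontrivial unramified cover of any complex manifold. Its Picard number equals
$b_2$, its cone of curves is spanned by finitely many extremal rays, and every
nef divisor is semiample. Each extremal ray has an elementary contraction, and a
divisor of degree zero on the ray is numerically a pullback.

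We also need two deeper theorems. The first extends Kawamata's subadjunction
formula \cite{Kaw98}. Recall that $V$ is a \emph{log canonical center} of
$(M,\Delta)$ if the pair is log canonical at the generic point of $V$ and $V$ is
the center of a divisor with log discrepancy zero.

\begin{theorem}[{\cite[Theorem~1.1]{FH22}, \cite{FH23}}]\label{thm:adj}
Let $\Delta$ be an effective $\mathbb Q$-divisor on a projective manifold $M$,
and let $\nu:V^\nu\to M$ be the normalization of a log canonical center $V$.
Then $\nu^*(K_M+\Delta)-K_{V^\nu}$ is $\mathbb R$-linearly equivalent to the sum
of an effective divisor and the pushforward of a nef divisor from a birational
model of $V^\nu$.
\end{theorem}

\begin{theorem}[{\cite[Theorem~A.1]{OSW16}, extending \cite{OSWW17}}]\label{thm:osw}
Suppose that a projective manifold of Picard number $r$ has $r$ linearly
independent $K$-negative extremal rays whose contractions are smooth morphisms
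with fiber $\PP^1$. Then it is the complete flag manifold of a semisimple group.
\end{theorem}

\subsection{Totally geodesic fibrations}\label{subsec:fib}

Let $\pi:M\to N$ be a proper holomorphic submersion from a K\"ahler manifold,
with totally geodesic fibers. The orthogonal complement of the fibers is an
Ehresmann connection. Its parallel transport preserves the fiber metrics because
the second fundamental form vanishes. It preserves their K\"ahler forms because
$d\omega=0$. Thus it acts by holomorphic isometries.

Suppose that $N$ and the fiber $F$ are simply connected. The \emph{holonomy
group} $H$ of $\pi$ is then a connected Lie subgroup of the compact isometry
group of $F$. We have $M=\cP\times_HF$, where the holonomy bundle $\cP$ is a
principal $H$-bundle in which any two points are joined by a horizontal path. By
the Ambrose--Singer theorem, the values of its curvature $\Theta$ span the Lie
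algebra $\fh$.

Let $\mu$ be the moment map of mean value zero for the closure of $H$ acting on
$F$. Evaluating $d\omega=0$ on two horizontal lifts $\tilde v,\tilde w$ and a
vertical vector shows that $\omega(\tilde v,\tilde w)$ is a Hamiltonian for
$\Theta(v,w)$ on each fiber; compare \cite[Chapter~1]{GLS96}. With a suitable
sign convention, the horizontal part of $\omega$ at
$[u,p]\in\cP\times_HF$ is therefore
\begin{equation}\label{eq:coupling}
\omega_N+\langle\mu(p),\Theta_u\rangle,
\end{equation}
where the form $\omega_N$ on $N$ is its average over the fiber.

\section{The mixed scalar curvature of a flag manifold}\label{sec:flag}

We prove Theorem~\ref{thm:flag}. For $X\in\fm_+$ and $t\geq0$, let $X_t$ be the
sum of the components of $X$ in the eigenspaces of $D$ with eigenvalue greater
than $t$. For $W\in\fg$, write $W_+,W_0,W_-$ for its components in the positive,
zero, and negative eigenspaces.

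\subsection{Bisectional curvature as a difference of squares}

\begin{proposition}\label{prop:bisec}
For all $X,Y\in\fm_+$,
\begin{equation}\label{eq:bisec}
R(X,\overline X,Y,\overline Y)=\int_0^\infty\|[X_t,Y_t^*]\|^2\,dt
-\int_0^\infty\!\!\int_0^\infty\|D^{-1/2}[X_s,Y_t]\|^2\,ds\,dt .
\end{equation}
\end{proposition}

\begin{proof}
Take eigenvectors $X,U,Y,V$ as in \eqref{eq:lohove}. The Jacobi identity and the
invariance of $B$ give
\begin{align*}
B([X,V^*],[Y,U^*])&=\langle[X,V^*],[U,Y^*]\rangle,\\
B([X,U^*],[Y,V^*])&=\langle[X,V^*],[U,Y^*]\rangle-\langle[X,Y],[U,V]\rangle .
\end{align*}
When $a+c=b+d$, we have
\[
\min(a,b)\min(c,d)+\min(a,d)\min(c,b)=(a+c)\min(a,b,c,d).
\]
Indeed, by symmetry we may assume that $a$ is the smallest of the four numbers.
Then $c$ is the largest, and the left side is $a(d+b)$. Hence
\begin{align*}
R(X,\overline U,Y,\overline V)={}&\min(a,b,c,d)\,\langle[X,V^*],[U,Y^*]\rangle\\
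&-\frac{\min(a,b)\min(c,d)}{a+c}\,\langle[X,Y],[U,V]\rangle .
\end{align*}
This also holds when $a+c\neq b+d$, since both inner products then vanish. Write
each minimum as the integral of a product of indicator functions, and expand $X$
and $Y$ in eigenvectors.
\end{proof}

\subsection{A sum of squares}

For subspaces $S_1,S_2,S_3$ of $T=\fm_+$, define
\[
\tau(S_1,S_2,S_3)=\sum_{X,Y,Z}\int_0^\infty\!\!\int_0^\infty
|\langle[X_s,Y_t],Z\rangle|^2\,ds\,dt,
\]
where $X,Y,Z$ run through $g$-unitary frames of $S_1,S_2,S_3$. This number is
nonnegative and independent of the frames. It is symmetric in the first two
arguments and additive under $g$-orthogonal sums in each argument.

\begin{proof}[Proof of Theorem~\ref{thm:flag}]
We will show that
\begin{equation}\label{eq:sos}
\Mix(S)=\sum_{X,Y}\int_0^\infty\|[X_t,Y_t^*]_0\|^2\,dt
+\tau(S,S,S^\perp)+\tau(S^\perp,S^\perp,S),
\end{equation}
where $X$ and $Y$ run through $g$-unitary frames of $S$ and $S^\perp$.

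If $Z$ runs through a $g$-unitary frame of $T$, then $D^{1/2}Z$ runs through a
unitary frame for $\langle\cdot,\cdot\rangle$. Thus
$\|D^{-1/2}W\|^2=\sum_Z|\langle W,Z\rangle|^2$ for $W\in T$. The negative terms
in \eqref{eq:bisec} therefore add up to $-\tau(S,S^\perp,T)$.

Using a frame of eigenvectors, we also find
\[
\sum_Z\int_0^\infty|\langle Z_s,W\rangle|^2\,ds=\|W_+\|^2,\qquad W\in\fg .
\]
Apply this to $\langle[Z_s,Y_t],X\rangle=\langle Z_s,[X,Y_t^*]\rangle$. The
components of $X$ with eigenvalue at most $t$ do not contribute to
$[X,Y_t^*]_+$, so
\[
\tau(T,S^\perp,S)=\sum_{X,Y}\int_0^\infty\|[X_t,Y_t^*]_+\|^2\,dt .
\]
Exchanging $S$ and $S^\perp$ and taking adjoints gives the same formula for
$\tau(T,S,S^\perp)$, with $[X_t,Y_t^*]_-$ in place of $[X_t,Y_t^*]_+$.
Consequently $\Mix(S)$ is the first term of \eqref{eq:sos} plus
\[
\tau(T,S^\perp,S)+\tau(T,S,S^\perp)-\tau(S,S^\perp,T).
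\]
Split $T=S\oplus S^\perp$ in each term. The terms $\tau(S,S^\perp,S)$ and
$\tau(S,S^\perp,S^\perp)$ cancel, and \eqref{eq:sos} follows.
\end{proof}

\begin{example}
On $\mathrm{SU}(3)/T^2$, take the metric in which $E_{12},E_{23},E_{13}$ have
eigenvalues $1,1,2$. The bisectional curvature of the first two directions is
$-\frac12$, and that of either one with the third is $\frac12$. Hence $\Mix$
vanishes on $\mathbb CE_{12}$ and $\mathbb CE_{23}$. These lines are tangent to
the two $\PP^1$-fibrations, as Theorem~\ref{thm:structure} predicts.
\end{example}

\section{Contractions are totally geodesic fibrations}\label{sec:contr}

We prove Theorem~\ref{thm:structure}(1). Throughout this section, $M$ is Fano
and $\Mix\geq0$. For an irreducible subvariety $V\subset M$ of dimension
$m\geq1$, with normalization $\nu:V^\nu\to M$, put
\[
d(V)=(K_{V^\nu}-\nu^*K_M)\cdot[\nu^*\omega]^{m-1}.
\]
For smooth $V$ this is the degree of the normal bundle. Curvature bounds $d(V)$
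from below, and adjunction bounds it from above on the fibers of a contraction.

\subsection{The degree of a normal bundle}

\begin{lemma}\label{lem:degree}
We have $d(V)\geq0$. If $d(V)=0$, then $V^\nu$ is smooth, $\nu$ is a totally
geodesic immersion, and $\Mix$ vanishes on its tangent spaces.
\end{lemma}

\begin{proof}
Choose a resolution $f:\widetilde V\to M$ of $V$ on which the tangent bundle of
$V_{\mathrm{reg}}$ extends to a subbundle $S\subset f^*TM$. Let $Q=f^*TM/S$. The
differential of $f$ maps $T\widetilde V$ into $S$, so
\[
c_1(Q)=K_{\widetilde V}-f^*K_M-J
\]
with $J$ effective. Divisors exceptional over $V^\nu$ have degree zero against
$f^*\omega^{m-1}$. The curvature formula for a quotient bundle now gives
\begin{equation}\label{eq:gauss}
d(V)\geq c_1(Q)\cdot[f^*\omega]^{m-1}
=c_m\int_{V_{\mathrm{reg}}}\bigl(\Mix(TV)+|\II|^2\bigr)\,\omega^m\geq0,
\end{equation}
where $c_m>0$. If $d(V)=0$, then $\Mix(TV)$ and $\II$ vanish on
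$V_{\mathrm{reg}}$.

It remains to examine the singular points. Let $\widehat V$ be the closure of
the set of tangent planes of $V_{\mathrm{reg}}$ in the Grassmann bundle of $M$.
The unit vectors in the planes over $V_{\mathrm{sing}}$ have real codimension at
least two in the sphere bundle over $\widehat V$. Hence almost every geodesic
tangent to $V_{\mathrm{reg}}$ stays in $V_{\mathrm{reg}}$ for all time. By
continuity, $\exp_x(S)\subset V$ for every $(x,S)\in\widehat V$. The image of a
small ball in $S$ is a real $2m$-dimensional submanifold contained in $V$, so it
is a complex submanifold.

Given a local analytic branch of $V$ at $x$, let $S$ be a limit of its tangent
planes $S_j$ at regular points $x_j\to x$. The images of small balls of a fixed
radius in $S_j$ lie in this branch, and so does their limit. The branch thus
coincides with $\exp_x(S)$ near $x$ and is smooth.
\end{proof}

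The next lemma treats a component of a fiber as a log canonical center. Cao and
H\"oring \cite{CH20} use the same idea for exceptional loci.

\begin{lemma}\label{lem:fiber}
Let $\pi:M\to N$ be a nontrivial contraction. Then $\dim N<\dim M$. Every
irreducible component $V$ of a fiber has $d(V)=0$, and
$K_{V^\nu}\equiv\nu^*K_M$.
\end{lemma}

\begin{proof}
Let $V$ be a component of $\pi^{-1}(y)$ of dimension $m\geq1$. Let $E$ be an
effective divisor on $M$, possibly zero, and choose a rational $\varepsilon>0$
such that $(M,\varepsilon E)$ is klt. Let $c$ be the log canonical threshold of
the ideal $\fm_y\mathcal O_M$ with respect to this pair at the generic point of
$V$. Take a very ample divisor $A$ on $N$ and an integer $l>c$. Let
$D_1,\ldots,D_l$ be the pullbacks of general members of $|A|$ through $y$, and
put
\[
\Delta=\varepsilon E+\frac cl(D_1+\cdots+D_l).
\]
Near its generic point, $V$ is the zero set of $\fm_y\mathcal O_M$. Thus $V$ is
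a log canonical center of $(M,\Delta)$. Each $D_i$ is numerically trivial on
$V$, so Theorem~\ref{thm:adj} gives
\[
d(V)\leq\varepsilon\,\nu^*E\cdot[\nu^*\omega]^{m-1}.
\]
If $\pi$ is birational, a multiple of $\pi^*A$ is the sum of an ample divisor
and an effective divisor $E$. Then $-E$ is ample on $V$, and $d(V)<0$. This
contradicts Lemma~\ref{lem:degree}. Hence $\dim N<\dim M$.

Now take $E=0$. We obtain $d(V)=0$, so $V^\nu$ is smooth. The class
$\nu^*K_M-K_{V^\nu}$ is pseudoeffective by Theorem~\ref{thm:adj}. It has degree
zero against a K\"ahler class, and is therefore numerically trivial.
\end{proof}

In particular, the curves in each extremal ray cover $M$. It follows that
\begin{equation}\label{eq:nef}
\text{every effective divisor on $M$ is nef.}
\end{equation}

\subsection{Smoothness}

\begin{proof}[Proof of Theorem~\ref{thm:structure}(1)]
Let $N^\circ$ be the set of smooth points of $N$ over which $\pi$ is a
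submersion. The fibers over $N^\circ$ are totally geodesic Fano manifolds. By
Section~\ref{subsec:fib}, they are all holomorphically isometric to one of them,
say $F$. Put $k=\dim F$.

Let $\mathcal C$ be the closure of this family in the Chow variety of $M$.
Totally geodesic isometric immersions of $F$ form a compact set in the smooth
topology. Every member of $\mathcal C$ is therefore the image of a totally
geodesic holomorphic immersion $f:F\to M$ with $f^*K_M\equiv K_F$. The map $f$
is a covering of the normalization of its image. As $F$ is Fano, $f$ is that
normalization. Each member of $\mathcal C$ lies in a fiber of $\pi$, and the
members cover $M$.

\smallskip
\emph{The fibers have dimension $k$.} Suppose that a component $V$ of a fiber
has dimension $m>k$. We claim that a general point $x\in V$ lies on only
finitely many members of $\mathcal C$. All such members are contained in $V$. If
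the claim fails, there is an irreducible family of members that covers $V$ and
has dimension greater than $m-k$. A general member of this family lifts to an
immersion $F\to V^\nu$. Its normal bundle $Q$ is generically spanned by the
infinitesimal deformations in the family, and $c_1(Q)=0$ by
Lemma~\ref{lem:fiber}. Thus $Q$ is trivial and $h^0(Q)=m-k$. This bounds the
dimension of the family and proves the claim.

By Zariski's main theorem, the rational map $\varphi:M\dashrightarrow\mathcal C$
is regular near $x$. It is not constant on $V$ there, since $m>k$. Take a
general hyperplane section of $\mathcal C$ through $\varphi(x)$, and let $E$ be
the closure of its preimage. The divisor $E$ meets $V$ without containing it, so
it has positive degree on some curve in $V$. On the other hand, $E$ misses the
general fiber of $\pi$. Every extremal ray contracted by $\pi$ has a curve in
the general fiber, because its curves cover $M$. Hence $E$ has degree zero on
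all curves contracted by $\pi$, a contradiction.

\smallskip
\emph{The map $\pi$ is a submersion.} Let $\mathcal L$ be the closure, in the
Grassmann bundle, of the set of tangent planes to the fibers over $N^\circ$. A
plane in $\mathcal L$ over $x$ is tangent to a member of $\mathcal C$. It is
therefore the tangent plane of one of the finitely many smooth branches of the
fiber through $x$. Thus $\mathcal L\to M$ is finite and birational, and hence an
isomorphism.

We obtain a regular holomorphic foliation of $M$. Each immersion $f$ is a
covering of a leaf, so all leaves are isomorphic to $F$. They are compact and
simply connected. By Reeb stability they are the fibers of a holomorphic
submersion. A fiber of $\pi$ is a connected finite union of leaves, and hence a
single leaf. As $N$ is normal, this submersion is $\pi$. The assertions about
the metric follow from Lemmas~\ref{lem:degree} and~\ref{lem:fiber}.
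\end{proof}

\section{The holonomy of a contraction}\label{sec:hol}

From now on we assume, in addition, that $g$ is irreducible. Let $\pi:M\to N$ be
a nontrivial contraction. Its fiber $F$ is Fano and $N$ is simply connected, so
the notation of Section~\ref{subsec:fib} applies.

\subsection{Transitivity}

\begin{proof}[Proof of Theorem~\ref{thm:structure}(2)]
The normal bundle of a fiber is trivial, and its metric is given by
\eqref{eq:coupling}. As in \eqref{eq:gauss}, the trace over the fiber of the
curvature of its determinant is $\Mix(TF)+|\II|^2=0$. The logarithm of the
determinant of the metric is thus harmonic on $F$. Hence, for each $u\in\cP$,
\begin{equation}\label{eq:det}
\det\bigl(\omega_N+\langle\mu(p),\Theta_u\rangle\bigr)
\quad\text{is independent of }p\in F .
\end{equation}

Suppose that $\mu(F)$ contains a segment with endpoints $\xi_0$ and $\xi_1$.
Along this segment, \eqref{eq:coupling} is an affine family of positive
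Hermitian forms with constant determinant. Since $\log\det$ is strictly concave,
the family is constant. Thus $\langle\xi_1-\xi_0,\Theta_u\rangle=0$ for all $u$,
and $\xi_1-\xi_0$ annihilates $\fh$.

By Kirwan's theorem \cite{Kir84}, $\mu(F)$ meets a closed Weyl chamber of the
compact group $\overline H$ in a convex polytope. All points of this polytope
have the same restriction to $\fh$. Moreover, $\overline H$ is generated by $H$
and a central torus. The moment map of $H$ therefore maps $F$ onto a single
coadjoint orbit $O\subset\fh^*$. A central element of $\fh$ has constant
Hamiltonian, so it is zero. Hence $H$ is semisimple and compact, and
$\overline H=H$.

Fix $\xi\in O$, with connected stabilizer $L$, and put $F'=\mu^{-1}(\xi)$. By
equivariance, $F=H\times_LF'$. For $v$ in the Lie algebra of $L$, the function
$\langle\cdot,v\rangle$ on $O$ is critical at $\xi$. The Hamiltonian of $v$ is
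therefore critical along $F'$. Thus $L$ acts trivially on $F'$, and
$F=O\times F'$.

At $p\in F'$, the space $T_pF'$ is the fixed space of $L$, and the tangent space
of the orbit is the sum of the nontrivial $L$-submodules. These two spaces are
complex and orthogonal. The K\"ahler form on each orbit is the Kirillov form of
$O$, which admits only one compatible invariant complex structure. Hence
$F=O\times F'$ is a K\"ahler product. Finally, the horizontal metric
\eqref{eq:coupling} depends on $p$ only through $\mu(p)$. It follows that
\[
M=(\cP\times_HO)\times F'
\]
is a Riemannian product. The first factor has positive dimension, so $F'$ is a
point.
\end{proof}

\subsection{Comparison of two contractions}

We may now write $F=H/L$ and $M=\cP/L$. Let $\cD_\pi$ be the painted Dynkin
diagram of $H/L$. Since $H$ acts effectively, each component of $\cD_\pi$
contains a painted node. When $F$ admits several transitive groups, as
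$\PP^{2m-1}$ does, the holonomy selects one of them. The next lemma shows that
these choices are compatible.

\begin{lemma}\label{lem:compare}
Let $\pi':M\to N'$ be the contraction of an extremal ray that is contracted by
$\pi$. Then $N'=\cP/L'$, where $L'\supset L$ is obtained by turning one painted
node white. The holonomy group of $\pi'$ is the image of $L'$ in the isometry
group of $L'/L$. Its holonomy bundle and connection are induced from
$\cP\to\cP/L'$.
\end{lemma}

\begin{proof}
The restriction from $H^2(M,\mathbb R)$ to a fiber of $\pi'$ is surjective, by
the invariant cycle theorem and the simple connectivity of $N'$. All curves in
the fiber are numerically proportional in $M$, so the fiber has $b_2=1$. On each
fiber of $\pi$, the map $\pi'$ is therefore the contraction $H/L\to H/L'$ of one
painted node. By connectedness the node does not depend on the fiber. This gives
$N'=\cP/L'$.

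The root spaces of $H/L$ are mutually orthogonal. The orthogonal complement of
the fibers of $H/L\to H/L'$ thus defines the canonical connection on
$H\to H/L'$. Hence the orthogonal connection of $\pi'$ is induced by the
$\mathfrak l'$-component of the connection form of $\cP$. A path in $\cP$ that
is horizontal over $N$ is also horizontal over $N'$, and such paths join any two
points of $\cP$. The holonomy group of $\cP\to N'$ is therefore all of $L'$.
\end{proof}

In particular, $\cD_{\pi'}$ is obtained from $\cD_\pi$ by deleting the other
painted nodes and keeping the component of the remaining one.

\section{Rigidity in higher rank}\label{sec:main}

We prove Theorem~\ref{thm:main}. The implication (3)$\Rightarrow$(1) follows
from Theorem~\ref{thm:flag}, and (1)$\Rightarrow$(2) is immediate. Assume (2).
Put $r=b_2(M)\geq3$, and fix linearly independent extremal rays
$R_1,\ldots,R_r$, with contractions $\pi_i:M\to N_i$. The hypothesis on $b_2$
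enters through the following lemma.

\begin{lemma}\label{lem:pair}
Any two rays $R_i,R_j$ are contracted by a common nontrivial contraction.
\end{lemma}

\begin{proof}
Call two points equivalent if they are joined by a chain of fibers of $\pi_i$
and $\pi_j$. By Campana's theorem \cite[IV.4.16]{Kol96}, there is a proper
morphism $q$, defined on a dense open subset of $M$, whose fibers are
equivalence classes.

Since $r\geq3$, some nonzero divisor class vanishes on both rays. It is
numerically a pullback under both $\pi_i$ and $\pi_j$. If it is numerically
trivial on a subvariety $W$, then it is so on $\pi_i^{-1}\pi_i(W)$ and
$\pi_j^{-1}\pi_j(W)$. Hence $M$ is not a single equivalence class, and $q$ is
not constant.

The closure of the preimage of a divisor under $q$ is a nonzero effective
divisor that misses the general fiber of $q$. It has degree zero on $R_i$ and
$R_j$. By \eqref{eq:nef} it is nef, and hence semiample. It defines the required
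contraction.
\end{proof}

\subsection{Levi factors}

For a nontrivial contraction $\pi$, put $\fg_\pi=\cP\times_H\fh^{\mathbb C}$.
This is a parallel subbundle of the bundle on $N$ of holomorphic vector fields
along the fibers. The $\bar\partial$-operator of the latter bundle is the Lie
derivative along horizontal lifts of type $(0,1)$. Thus $\fg_\pi$ is a
holomorphic bundle of Lie algebras.

The fields that vanish at a given point of $M$ form a parabolic subalgebra. We
obtain holomorphic bundles
\[
\fp_\pi\subset\pi^*\fg_\pi,\qquad \fs_\pi=\fp_\pi/\rad\fp_\pi
\]
on $M$. The second one is a direct sum of bundles of simple Lie algebras, one
for each component of the white part of $\cD_\pi$. We call them the \emph{Levi
factors} of $\pi$. Isomorphisms between Levi factors are understood to be
isomorphisms of holomorphic Lie algebra bundles over $M$.

\begin{lemma}\label{lem:levi}
\leavevmode
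\begin{enumerate}
\item Distinct Levi factors of $\pi$ are not isomorphic, and a Levi factor has
no nontrivial automorphism.
\item Suppose that $\pi$ contracts $R_i$. The Levi factors of $\pi_i$ are those
Levi factors of $\pi$ whose diagrams are adjacent to the painted node of $R_i$.
The other Levi factors of $\pi$ are pullbacks from $N_i$.
\item For all $i,j$, a Levi factor of $\pi_j$ is either isomorphic to a Levi
factor of $\pi_i$ or is a pullback from $N_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\fa,\fa'$ be Levi factors of $\pi$. On a fiber $H/L$, the bundle
$\operatorname{Hom}(\fa,\fa')$ is a sum of irreducible homogeneous bundles whose
weights lie in the span of the white simple roots. A nonzero dominant weight
involves every simple root of some component of $\cD_\pi$, and thus a painted
one. By the Borel--Weil theorem, only the trivial summands have sections.
Schur's lemma shows that there are none if $\fa\neq\fa'$, and that the sections
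are scalars if $\fa=\fa'$. A scalar automorphism of a simple Lie algebra is the
identity. This proves (1).

For (2), consider the fields in $\fg_\pi$ that are tangent to a given fiber of
$\pi_i$. They form a holomorphic bundle $\fp'$ of parabolic subalgebras on
$N_i$. Its diagram is obtained by turning the node of $R_i$ white. By
Lemma~\ref{lem:compare}, restriction to the fiber maps $\fp'$ onto
$\fg_{\pi_i}$. It identifies $\fg_{\pi_i}$ with the simple summand of
$\fp'/\rad\fp'$ containing this node, and it maps $\fp_\pi$ onto $\fp_{\pi_i}$.
This gives the first assertion. A white component that is not adjacent to the
node remains a component when the node is turned white. Its Levi factor is
therefore the pullback of a simple summand of $\fp'/\rad\fp'$.

For (3), use Lemma~\ref{lem:pair} to find $\pi$ contracting both rays, and apply
(2) to $j$ and to $i$.
\end{proof}

\subsection{The complex structure}

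For a holomorphic bundle $\fa$ of semisimple Lie algebras over a projective
manifold, let $\cB(\fa)$ be the bundle of its Borel subalgebras. This is a
projective manifold, and each node of the Dynkin diagram gives a smooth
$\PP^1$-fibration of it. A Borel subalgebra lies in exactly one parabolic
subalgebra of a given type, so
\[
\cB(\fs_\pi)=\cB(\fg_\pi)=\cP/T,
\]
where $T\subset L$ is a maximal torus of $H$.

Choose one representative of each isomorphism class of Levi factors of
$\pi_1,\ldots,\pi_r$. Let $\fs$ be their direct sum, and put
\[
\widehat M=\cB(\fs)\longrightarrow M .
\]

\begin{proposition}\label{prop:complex}
The manifold $\widehat M$ is the complete flag manifold of a complex semisimple
group $G$, and $M=G/P$ for a parabolic subgroup $P$.
\end{proposition}

\begin{proof}
The Picard number of $\widehat M$ is $r+\operatorname{rank}\fs$, where
$\operatorname{rank}\fs$ is the number of nodes in the diagram of $\fs$. These
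nodes give smooth $\PP^1$-fibrations whose fibers are numerically independent
and are contracted in $M$.

Fix $i$. By parts (1) and (3) of Lemma~\ref{lem:levi}, we have
$\fs\cong\fs_{\pi_i}\oplus\pi_i^*\fa_i$ for a bundle $\fa_i$ of semisimple Lie
algebras on $N_i$. Hence
\[
\widehat M\cong\cB(\fs_{\pi_i})\times_M\cB(\pi_i^*\fa_i)
=\cB(\fg_{\pi_i})\times_{N_i}\cB(\fa_i).
\]
The painted node of $\cD_{\pi_i}$ gives a smooth $\PP^1$-fibration of
$\cB(\fg_{\pi_i})$ over $N_i$, and thus of $\widehat M$. Its fibers map to
curves in $R_i$.

Altogether we have $r+\operatorname{rank}\fs$ smooth $\PP^1$-fibrations with
numerically independent fibers. Each is the contraction of a $K$-negative
extremal ray. Theorem~\ref{thm:osw} shows that $\widehat M$ is a complete flag
manifold. As $\widehat M\to M$ is a contraction, $M$ has the form $G/P$.
\end{proof}

\subsection{The metric}

It remains to prove that $g$ is homogeneous. We construct an action of the Weyl
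group of $G$ on a space of closed forms that contains $\omega$, and use it to
compare volume forms.

For a simple root $\alpha$ of $G$, let $\sigma_\alpha$ be the corresponding
$\PP^1$-fibration of $\widehat M$. We now know that $R_1,\ldots,R_r$ are all the
extremal rays of $M$. By Lemma~\ref{lem:levi}, each $\fs_\pi$ is a direct
summand of $\fs$ in a unique way. This gives a projection $\widehat M\to\cP/T$
and identifies the nodes of $\cD_\pi$ with simple roots of $G$. For
$\alpha\in\cD_\pi$, the fibers of $\sigma_\alpha$ map isomorphically onto the
fibers of the corresponding fibration of $\cP/T$. The compact group $H$ gives
these fibers a round metric of area one. Let $s_\alpha$ denote their antipodal
map. On $\cP/T$ it is the right action of the reflection in $\alpha$.

The $\mathfrak t$-component of the connection form of $\cP$ is a connection on
$\cP\to\cP/T$. Pairing its curvature with $\lambda\in\mathfrak t^*$ gives a
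closed real form $\kappa_\lambda$. It has type $(1,1)$, since $\Theta$ does by
\eqref{eq:coupling}. We normalize it so that $\kappa_\alpha$ represents the
first Chern class of the relative tangent bundle of $\sigma_\alpha$. These forms
have the following properties.
\begin{enumerate}
\item[(a)] On a fiber of $\sigma_\alpha$, the form $\kappa_\lambda$ is
$\langle\lambda,\alpha^\vee\rangle$ times the round area form.
\item[(b)] If $\langle\lambda,\alpha^\vee\rangle=0$, then $\kappa_\lambda$ is a
pullback under $\sigma_\alpha$.
\item[(c)] We have $s_\alpha^*\kappa_\lambda
=\kappa_{\lambda-\langle\lambda,\alpha^\vee\rangle\alpha}$.
\end{enumerate}
Indeed, (a) and (c) follow from the equivariance of the connection form. In (b),
$\lambda$ extends to a character of the Lie algebra generated by $\mathfrak t$
and $\mathfrak{su}(2)_\alpha$.

By Lemmas~\ref{lem:compare} and~\ref{lem:pair}, the round metric, the map
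$s_\alpha$, and the form $\kappa_\alpha$ on $\widehat M$ do not depend on the
choice of $\pi$ with $\alpha\in\cD_\pi$. Define $\kappa_\lambda$ on $\widehat M$
by linearity for every $\lambda$ in the real span of the roots of $G$. Any two
simple roots lie in a common $\cD_\pi$, by Lemma~\ref{lem:pair}. Hence (a)--(c)
hold on $\widehat M$ for all $\lambda$ and $\alpha$.

If $\lambda$ is orthogonal to the white roots of $M$, then (b) shows that
$\kappa_\lambda$ is the pullback of a form $\omega_\lambda$ on $M$. Let
$\Delta_M$ be the set of positive roots that are not combinations of white
roots.

\begin{lemma}\label{lem:volume}
There are $\xi$ and $\delta$ with $\omega=\omega_\xi$ and
$\Ric(\omega)=\omega_\delta$. For every $\lambda$ orthogonal to the white roots,
\begin{equation}\label{eq:volume}
\omega_\lambda^n=\prod_{\beta\in\Delta_M}
\frac{\langle\lambda,\beta^\vee\rangle}{\langle\xi,\beta^\vee\rangle}\;\omega^n .
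\end{equation}
\end{lemma}

\begin{proof}
The forms $\kappa_\lambda$ represent all of $H^2(\widehat M,\mathbb R)$. Suppose
that a closed real $(1,1)$-form restricts to a multiple of the round form on
every fiber of every $\sigma_\alpha$. It differs from the cohomologous
$\kappa_\lambda$ by $\sqrt{-1}\partial\bar\partial u$, and $u$ is constant on
all these fibers by (a). Chains of such fibers connect $\widehat M$, so the form
equals $\kappa_\lambda$.

This applies to the pullback of $\omega$, since $\omega$ is invariant under the
holonomy group on each fiber of $\pi_i$. By \eqref{eq:det}, the restriction of
$\Ric(\omega)$ to such a fiber is the Ricci form of the fiber. Hence it applies
to $\Ric(\omega)$ as well.

Let $l=\dim\widehat M$, which is the number of positive roots. At each point,
$\kappa_\lambda^l$ is a homogeneous polynomial of degree $l$ in $\lambda$. By
(b), it vanishes on the hyperplane of each simple root. By (c), the set of
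$\lambda$ for which $\kappa_\lambda^l$ vanishes on all of $\widehat M$ is
invariant under the Weyl group. This set therefore contains all $l$ root
hyperplanes, and
\[
\kappa_\lambda^l=\prod_{\beta>0}\langle\lambda,\beta^\vee\rangle\;\Omega
\]
for a form $\Omega$ independent of $\lambda$.

Fix a regular dominant weight $\rho$. On each fiber of $\widehat M\to M$, the
argument of the first paragraph identifies $\kappa_\rho$ with an invariant form
in a K\"ahler class. Thus $\kappa_\rho$ is positive along these fibers. For
$\lambda$ orthogonal to the white roots, take the coefficient of $t^{l-n}$ in
$\kappa_{\lambda+t\rho}^l$. We obtain
\[
\kappa_\lambda^n\wedge\kappa_\rho^{l-n}
=c\prod_{\beta\in\Delta_M}\langle\lambda,\beta^\vee\rangle\;\Omega,
\]
where $c>0$ does not depend on $\lambda$. The left side is nowhere zero for
$\lambda=\xi$. Dividing by that case proves \eqref{eq:volume}.
\end{proof}

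\begin{proof}[Proof of Theorem~\ref{thm:main}]
The classes of $\omega_\xi$ and $\omega_\delta$ are K\"ahler. By
\eqref{eq:volume}, $\omega_\lambda$ is nondegenerate for all $\lambda$ on the
segment from $\xi$ to $\delta$. Hence $\omega_\delta$ is a K\"ahler form. Its
volume form is a constant multiple of $\omega^n$, so
\[
\Ric(\omega_\delta)=\Ric(\omega)=\omega_\delta .
\]
By Matsushima's theorem \cite[Theorem~3]{Mat72}, this K\"ahler-Einstein metric
on $G/P$ is invariant under a compact connected group $K$ acting transitively.
Differentiating \eqref{eq:volume} at $\delta$ in the direction $\xi$ shows that
$\omega$ has constant trace with respect to $\omega_\delta$. Thus $\omega$ is
harmonic for $\omega_\delta$, and is therefore $K$-invariant. Together with
Proposition~\ref{prop:complex}, this proves (3).
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{Second Betti number one}

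\begin{proposition}
For $n\geq66$, the metric induced on the Fermat cubic
$\{\sum z_i^3=0\}\subset\PP^{n+1}$ has $\Ric>0$ and $\Mix(S)>0$ for every
nonzero proper subspace $S$.
\end{proposition}

\begin{proof}
Represent a point by a unit vector $z$. In a unit normal direction, the second
fundamental form is, up to a phase,
\[
\II(X,Y)=\frac{2\sum z_iX_iY_i}{(\sum|z_i|^4)^{1/2}} .
\]
The sum $\sum|z_i|^4$ is at least $\max|z_i|^4$ and at least $1/(n+2)$. It is
therefore at least $\max|z_i|^2/\sqrt{n+2}$. For a unit vector $X$ this gives
$\sum_j|\II(X,e_j)|^2\leq4\sqrt{n+2}$. By the Gauss equation,
$\Ric\geq n+1-4\sqrt{n+2}>0$. If $\dim S=k$, then
\[
\Mix(S)=k(n-k)-\sum_{i\leq k<j}|\II(e_i,e_j)|^2
\geq\min(k,n-k)\Bigl(\frac n2-4\sqrt{n+2}\Bigr).
\]
The last factor is positive for $n\geq66$.
\end{proof}

These manifolds have $b_2=1$ and finite automorphism group. Thus
Theorem~\ref{thm:main} fails for $b_2=1$.

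\subsection{The examples of Li and Petersen}

Each of the three Fano manifolds in \cite[Theorem~1.3]{LP26} has a birational
contraction. The manifolds of dimensions four and five are the blow-ups of
$\PP^4$ and $\PP^5$ along a line. The K\"ahler-Einstein 13-fold maps
birationally onto the join of two copies of $\PP^1\times\PP^5$ in $\PP^{23}$,
contracting a $\PP^5$ over each point of either copy. By
Theorem~\ref{thm:structure}, none of the three admits a K\"ahler metric with
$\Mix\geq0$.

\end{document}
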